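# Shannon Entropy Rate of Hidden Markov Processes in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A few transition probabilities specify a hidden Markov chain, yet the entropy rate of its output has no known closed form. The existing methods that apply to all chains have costs exponential in the number of digits wanted. Here, we give a deterministic algorithm that finds the entropy rate of any $N$-state chain to within $2^{-n}$ in time $(n+N)^{O(N)}B^{O(1)}$, where $B$ is the bit length of the chain's description. It assumes no positivity, contraction, or ergodicity, and its cost does not depend on a mixing time. Under the exponential time hypothesis, the exponent $O(N)$ is optimal up to a constant factor. We also show that mixed-state predictions and conditional block entropies converge exponentially for every finite chain, removing the hypotheses of earlier convergence theorems.

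## I. Introduction

An instrument rarely reports the state of the system it watches. It reports a coarse or noisy trace, whose unpredictability combines the system's own randomness with the observer's ignorance. Shannon's entropy rate [1] measures the part that no amount of observation removes. Suppose the mechanism is finite and completely known. How hard is it to find that number?

For a hidden Markov chain (HMC) that is *unifilar*, meaning that the state and emitted symbol determine the next state, Shannon gave a formula. For general HMCs, Blackwell [2] gave an integral over the observer's beliefs, or *mixed states*. Jurgens and Crutchfield [3] treat the mixed-state update as an iterated function system (IFS) and evaluate the integral along a random orbit. The error is statistical, so $n$ binary digits cost on the order of $4^n$ steps, multiplied by an autocorrelation time.

The general deterministic methods are also exponential in $n$. Birch's bounds [4] sum over all words of a given length. The recent variational bounds of Salek and Smith [5, Thm. 2] hold for every HMC, but their guarantee for $n$ digits uses an auxiliary alphabet of size of order $2^{(N-1)n}$, where $N$ is the number of states.

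Faster methods need special structure. Pollicott's expansion [6] converges superexponentially in the word length for positive chains, though it still enumerates all the words. Chains with unambiguous symbols admit rapidly convergent series [7]. Polynomial discretizations of transfer operators converge exponentially for analytic contracting maps [8], and a related expansion computes Lyapunov exponents of uniformly hyperbolic $2\times2$ products in time polynomial in $n$ [9]. These rates depend on the strength of the contraction. But the mixed-state IFS need not contract, and it can have many invariant measures even when the hidden chain is irreducible and aperiodic [10, 11].

The following shows that contraction is unnecessary. For each fixed $N$, one linear program of polynomial size gives $n$ digits of the entropy rate of any $N$-state HMC. To our knowledge, no such bound was previously available for any $N\ge2$.

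Section II sets out the background, and Sec. III develops an interpolation rule. Section IV introduces functions that certify the value of the entropy rate. The main result, Theorem 2, follows in Sec. V, together with a matching lower bound. Section VI states the form of contraction that does hold for all HMCs. The Supplementary Materials prove these last two results and work through examples.

## II. Hidden Markov Processes

**Definition 1.** A *hidden Markov chain* consists of states $\{1,\dots,N\}$, an alphabet of $k$ symbols, and a nonnegative $N\times N$ matrix $T^{(x)}$ for each symbol $x$, such that $T=\sum_xT^{(x)}$ is row stochastic. The entry $T^{(x)}_{ij}$ is the probability of emitting $x$ and moving to $j$ from state $i$.

Write $S_t$ for the state at time $t$ and $X_{0:\ell}=X_0\dots X_{\ell-1}$ for a block of output. For a word $w=x_0\dots x_{\ell-1}$, set
$$T^{(w)}=T^{(x_0)}\cdots T^{(x_{\ell-1})},\qquad r_w=T^{(w)}\mathbf 1,$$
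where $\mathbf 1$ is the column of ones. Then $T^{(x)}r_w=r_{xw}$ and $\sum_{|w|=\ell}r_w=\mathbf 1$.

Let $\Delta$ be the simplex of probability row vectors, with vertices $e_i$. If $S_0\sim\eta\in\Delta$, word $w$ has probability $\Pr_\eta(w)=\eta r_w$. Throughout, $\pi=\pi T$ is a stationary distribution, not necessarily unique, and $\Pr=\Pr_\pi$.

### A. Entropy Rate of HMCs

Entropies are in nats. Let $\phi(y)=-y\ln y$ for $y\ge0$, with $\phi(0)=0$. This function is concave and satisfies
$$\phi(sy)=s\,\phi(y)+y\,\phi(s).\tag{1}$$
For any nonnegative row vector $v$, define
$$H_\ell(v)=\sum_{|w|=\ell}\phi(vr_w).$$

**Definition 2.** The *entropy rate* is $h_\mu=\lim_{\ell\to\infty}H_\ell(\pi)/\ell$.

However long the block, its entropy is almost linear in the initial vector.

**Lemma 1.** For all $\ell$ and all $v\in[0,1]^N$,
$$0\le H_\ell(v)-H_0(v)-\sum_iv_iH_\ell(e_i)\le N\ln N .$$

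*Proof.* Write $v=s\eta$ with $\eta\in\Delta$ and $s\le N$. By Eq. (1), $H_\ell(v)=sH_\ell(\eta)+\phi(s)$, while $H_0(v)=\phi(s)$. The middle expression is therefore $s$ times the mutual information between $S_0\sim\eta$ and $X_{0:\ell}$. That information lies in $[0,\ln N]$. ∎

### B. Mixed States

An observer holding belief $\eta$ assigns symbol $x$ the probability $p^{(x)}(\eta)$ and, on seeing it, moves to belief $f^{(x)}(\eta)$:
$$p^{(x)}(\eta)=\eta T^{(x)}\mathbf 1,\qquad f^{(x)}(\eta)=\frac{\eta T^{(x)}}{p^{(x)}(\eta)} .$$
Symbols of probability zero are omitted. These functions form the IFS of Ref. [3]. Its orbit from $\eta_0=\pi$ is $\eta_t=\Pr(S_t=\cdot\mid X_{0:t})$. In particular, $\mathbb E\,\eta_t=\pi$.

## III. Interpolating the Entropy Kernel

We need to approximate the functions $\phi(vb)$, for a nonnegative row $v$ and column $b$, with exponential accuracy right up to their singularity at zero. We combine two standard devices: a geometrically graded mesh [12] and weights obtained by duality from a norming set [13]. The second relies on a classical inequality.

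**Theorem 1** (A. A. Markov; see [14]). If $q$ is a real polynomial of degree at most $m$, then on any interval of length $a$,
$$\max|q'|\le (2m^2/a)\max|q| .$$

Fix an integer $m\ge2$ and define the mesh
$$\Gamma=\{0\}\cup\Big\{2^{-j}\Big(1+\frac{i}{2m^2}\Big):1\le j\le m,\ 0\le i\le2m^2\Big\}.$$
It consists of $2m^3+2$ rational points of $[0,1]$.

**Lemma 2.** For each $y\in[0,1]$ there are real weights $\lambda_z(y)$, $z\in\Gamma$, with
$$\sum_z|\lambda_z(y)|\le2,\qquad\sum_z\lambda_z(y)=1,\qquad\sum_z\lambda_z(y)\,z=y,$$
such that every function $g(t)=\phi(\alpha+\gamma t)$ with $\alpha,\gamma\ge0$ satisfies
$$\Big|g(y)-\sum_z\lambda_z(y)g(z)\Big|\le\gamma\,2^{-m}.$$

*Proof.* Write $\mathcal E(g)=g(y)-\sum_z\lambda_z(y)g(z)$. We may take $\gamma>0$.

First suppose $y\le a=2^{-m}$. Put weight $1-y/a$ at $0$ and weight $y/a$ at $a$, so that $\mathcal E$ is nonnegative on concave functions. The function $g$ is concave. So is $\gamma\phi-g$, whose second derivative is $-\gamma/t+\gamma^2/(\alpha+\gamma t)\le0$. Hence
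$$0\le\mathcal E(g)\le\gamma\,\mathcal E(\phi)=\gamma a\,\phi(y/a)\le\gamma2^{-m}.$$

Otherwise $y\in I=[a,2a]$ for some $a=2^{-j}$ with $1\le j\le m$. Every point of $I$ is within $a/(4m^2)$ of $\Gamma\cap I$. By Theorem 1, every polynomial $q$ of degree at most $m$ obeys
$$\max_I|q|\le\max_{\Gamma\cap I}|q|+\tfrac12\max_I|q| .$$
So $q(y)$ is a linear functional of the values $(q(z))_{z\in\Gamma\cap I}$, with norm at most $2$ for the maximum norm. The Hahn–Banach theorem extends it to weights on $\Gamma\cap I$ with $\sum_z|\lambda_z|\le2$ and $\mathcal E(q)=0$ for all such $q$.

On $I$, for $r\ge2$,
$$|g^{(r)}(t)|=\frac{(r-2)!\,\gamma^r}{(\alpha+\gamma t)^{r-1}}\le(r-2)!\,\gamma\,a^{1-r}.$$
Let $q$ be the degree-$m$ Taylor polynomial of $g$ at the midpoint of $I$. Lagrange's remainder gives
$$|\mathcal E(g)|=|\mathcal E(g-q)|\le3\max_I|g-q|\le\frac{3\gamma a\,2^{-m-1}}{m(m+1)}\le\gamma2^{-m}.\qquad∎$$

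Now let $G=\Gamma^N$, whose points serve as rows or columns as needed. For $y\in[0,1]^N$ and $z\in G$, set $\lambda_z(y)=\prod_i\lambda_{z_i}(y_i)$. Then
$$\sum_{z\in G}|\lambda_z(y)|\le2^N,\qquad\sum_{z\in G}\lambda_z(y)\,z=y .\tag{2}$$

**Definition 3.** An HMC's *entropy kernel* is
$$D(v,b)=\sum_x\phi\big(vT^{(x)}b\big)-\phi(vb).$$

**Lemma 3.** Let $\delta=(N+1)2^{N-m}$. For every HMC and all $v,b\in[0,1]^N$,
$$\Big|D(v,b)-\sum_{z\in G}\lambda_z(v)D(z,b)\Big|\le\delta,\qquad\Big|D(v,b)-\sum_{z\in G}\lambda_z(b)D(v,z)\Big|\le\delta .$$

*Proof.* Take a nonnegative vector $\gamma$ and interpolate $y\mapsto\phi(\gamma\cdot y)$ one coordinate at a time. At step $i$, Lemma 2 gives an error of at most $\gamma_i2^{-m}$, and the earlier weights multiply it by at most $2^{i-1}$. The total error is at most $2^{N-m}\|\gamma\|_\infty$.

Apply this to each term of $D$. Both $\|T^{(x)}b\|_\infty$ and $\|vT^{(x)}\|_\infty$ are at most $\sum_{ij}T^{(x)}_{ij}$, and these bounds sum over $x$ to $N$. The term $\phi(vb)$ contributes at most another $2^{N-m}$. ∎

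Neither the weights nor the error bound depend on the transition probabilities.

## IV. Entropy Potentials

It is tempting to discretize the IFS with these weights and iterate. The weights are signed, however, and without contraction nothing evidently stops the errors from growing. We avoid iteration by searching for a single function that certifies the answer.

### A. Certifying the Entropy Rate

**Definition 4.** An *entropy potential* is a finite sum
$$u(v)=\sum_ba_b\,\phi(vb),$$
over columns $b\in[0,1]^N$, whose real coefficients satisfy $\sum_ba_b\,b=\mathbf 1$. Its *residual* is
$$R_a(v)=\sum_xu\big(vT^{(x)}\big)-u(v)=\sum_ba_bD(v,b).$$

**Proposition 1.** Suppose a column $c\in\mathbb R^N$ satisfies $|R_a(\eta)-\eta c|\le\epsilon$ for all $\eta\in\Delta$. Then $|h_\mu-\pi c|\le\epsilon$.

*Proof.* Equation (1) and the constraint on the coefficients give $u(s\eta)=s\,u(\eta)+\phi(s)$ for $\eta\in\Delta$ and $s\ge0$. Hence
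$$R_a(\eta)=\sum_x\phi\big(p^{(x)}(\eta)\big)+\sum_xp^{(x)}(\eta)\,u\big(f^{(x)}(\eta)\big)-u(\eta).\tag{3}$$
Evaluating at $\eta_t$ and taking expectations,
$$\mathbb E R_a(\eta_t)=H[X_t\mid X_{0:t}]+\mathbb E\,u(\eta_{t+1})-\mathbb E\,u(\eta_t).$$
The left side is within $\epsilon$ of $\mathbb E\,\eta_tc=\pi c$. Summing over $t<\ell$ gives
$$\big|H_\ell(\pi)+\mathbb E\,u(\eta_\ell)-u(\pi)-\ell\,\pi c\big|\le\ell\epsilon .$$
Since $u$ is bounded on $\Delta$, dividing by $\ell$ and taking the limit proves the claim. ∎

With a constant residual, Eq. (3) is the Poisson equation of average-cost dynamic programming, where approximate solution by linear programming is well established [15]. Here we ask only for a *linear* residual. This suffices because the mean mixed state is known. It is also what frees the next result from any mixing time.

### B. Potentials on the Grid

Set $A=N2^N$.

**Proposition 2.** Every HMC has an entropy potential with $b$ ranging over $G$ and $\sum_b|a_b|\le A$, and a column $c$, such that
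$$|R_a(v)-vc|\le A\delta\qquad\text{for all }v\in[0,1]^N .$$

*Proof.* Choose a positive integer $L\ge N\ln N/\delta$. For each word with $0\le|w|<L$ and $r_w\ne0$, put $s_w=\|r_w\|_\infty$ and $b_w=r_w/s_w$. Sums over $w$ below run over these words. Since the $r_w$ of each length sum to $\mathbf 1$,
$$\frac1L\sum_ws_wb_w=\mathbf 1,\qquad\frac1L\sum_ws_w\le N.\tag{4}$$
Define
$$R^*(v)=\frac1L\sum_ws_wD(v,b_w).$$
By Eq. (1),
$$s_wD(v,b_w)=D(v,r_w)-\phi(s_w)\,v(T-I)b_w,$$
and the last term is linear in $v$. The other terms telescope, because $T^{(x)}r_w=r_{xw}$ and $D(v,0)=0$:
$$\sum_wD(v,r_w)=\sum_{\ell<L}\big(H_{\ell+1}(v)-H_\ell(v)\big)=H_L(v)-H_0(v).$$
Lemma 1 now supplies a column $c$ with $|R^*(v)-vc|\le N\ln N/L\le\delta$ on $[0,1]^N$.

To move onto the grid, set
$$a_b=\frac1L\sum_ws_w\,\lambda_b(b_w),\qquad b\in G.$$
Equations (2) and (4) give $\sum_ba_bb=\mathbf 1$ and $\sum_b|a_b|\le A$. Lemma 3 gives $|R_a-R^*|\le N\delta$. The total error is at most $(N+1)\delta\le A\delta$. ∎

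This proof uses words of exponential length, but only to show that the coefficients exist. The algorithm computes neither the words nor the weights $\lambda$.

## V. Entropy of General HMCs

### A. Calculating the Entropy Rate

The input is an HMC with rational entries, written in $B$ bits, and a precision $n\ge1$.

1. Set $m=n+4N+3$ and form $G$, $\delta$, and $A$ as above.
2. For all $z,b\in G$, compute a rational $\widetilde D(z,b)$ within $\delta$ of $D(z,b)$.
3. Find $(a_b)_{b\in G}$ and $c\in\mathbb R^N$ satisfying
$$\sum_ba_b\,b=\mathbf 1,\qquad\sum_b|a_b|\le A,\qquad\Big|\sum_ba_b\widetilde D(z,b)-zc\Big|\le2A\delta\quad\text{for all }z\in G.\tag{5}$$
4. Return $c$.

**Theorem 2.** For every rational HMC, this algorithm returns a rational column $c$ such that, for every stationary distribution $\pi$,
$$|h_\mu-\pi c|\le2^{-n}.$$
It uses $(n+N)^{O(N)}B^{O(1)}$ bit operations, with absolute implied constants.

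*Proof.* The potential of Proposition 2 satisfies Eq. (5), since replacing $D$ by $\widetilde D$ changes its residual by at most $A\delta$. So step 3 has a solution.

Now take any solution. Restoring $D$ gives $|R_a(z)-zc|\le3A\delta$ on $G$. For $\eta\in\Delta$, Lemma 3 and Eq. (2) give
$$|R_a(\eta)-\eta c|\le A\delta+\Big|\sum_z\lambda_z(\eta)\big(R_a(z)-zc\big)\Big|\le(1+3\cdot2^N)A\delta .$$
Using $N(N+1)\le2^{N+1}$, the right side is at most
$$2^{N+2}A\delta=N(N+1)\,2^{3N+2-m}\le2^{4N+3-m}=2^{-n}.$$
Proposition 1 gives the stated accuracy.

For the cost, note that $|G|=(2m^3+2)^N=(n+N)^{O(N)}$. Each of the $|G|^2$ entries in step 2 requires $k+1$ evaluations of $\phi$, at rational arguments, to accuracy $\delta/(k+1)$. This takes time polynomial in $B$ and $m$. After splitting each $a_b$ into positive and negative parts, Eq. (5) is a rational linear system with $O(|G|)$ variables and constraints. By Khachiyan's theorem [16], a feasible rational system of linear inequalities can be solved in time polynomial in its bit length. ∎

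When $T$ is irreducible, $\pi$ is unique and is found by Gaussian elimination. Otherwise, one run of the algorithm serves all stationary distributions. The information rate of a finite-state channel driven by a stationary Markov source is a signed sum of three HMC entropy rates, so it obeys the same bound, with $N$ the number of joint states.

### B. Resource Requirements

For fixed $N$, Theorem 2 gives polynomial time, with a degree proportional to $N$. Must the degree grow?

We use the *exponential time hypothesis* (ETH), in the equivalent form given by the sparsification lemma [17]: there is an $s_0>0$ such that satisfiability of 3-CNF formulas with $M$ variables and clauses in total cannot be decided in time $O(2^{s_0M})$.

**Theorem 3.** Assume ETH. There are constants $\kappa>0$ and $N_0$ such that, for each fixed $N\ge N_0$, no deterministic algorithm finds the entropy rate of rational $N$-state HMCs to within $2^{-n}$ in time $O\big((B+n)^{\kappa N}\big)$.

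This holds even for HMCs in which $T$ is positive and every state, with probability at least $1/2$, emits a symbol that resets the mixed state to one fixed distribution.

Appendix A gives the proof. As in Theorem 2, the alphabet is part of the input. Under ETH, then, the optimal degree is $\Theta(N)$, and the difficulty is already present in processes that forget their past within a few steps.

## VI. Convergence of Mixed-State Predictions

Reference [3] justifies its orbit average by arguing that typical words contract the simplex. Although this can fail (Appendix C), it leaves a natural question: does an observer always learn to *predict* exponentially fast?

Convergence without a rate follows from Blackwell and Dubins [18]. Exponential convergence of $H[X_\ell\mid X_{0:\ell}]$ was proved by Birch for functions of positive chains [4] and by Travers and Crutchfield for unifilar HMCs [19]. Travers [20] proved it for *path-mergeable* HMCs, in which any two states can reach a common state on a common word, and noted that no bound was known for all finite HMCs. In fact, none of these hypotheses is needed.

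The support of $\pi$ is closed under transitions, so we may discard the other states and take $\pi$ positive.

**Theorem 4.** For every HMC with a positive stationary distribution $\pi$, there are $C<\infty$ and $\rho<1$ such that, for all $\eta\in\Delta$ and all $\ell,j\ge0$,
$$\sum_{|w|=\ell}\Pr\nolimits_\eta(w)\sum_{|w'|=j}\big|\Pr\nolimits_\eta(w'\mid w)-\Pr\nolimits_\pi(w'\mid w)\big|\le C\rho^\ell\tag{6}$$
and
$$0\le H[X_\ell\mid X_{0:\ell}]-h_\mu\le C\rho^\ell .\tag{7}$$

Appendix B gives the proof. The idea is to restrict the matrices to the span of the vectors $r_w$, which removes the directions that no observation can detect. On that span, long products always approach rank one.

## VII. Conclusion

We asked how hard it is to find the entropy rate of a known finite mechanism. With a fixed number of states, the cost is polynomial in the number of digits for every HMC. Under ETH, the degree of the polynomial is necessarily proportional to the number of states.

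The algorithm rests on two facts. Block entropy is nearly linear in the initial distribution, and the entropy kernel can be interpolated on one small grid in both of its arguments. Pfister [21] previously paired forward and backward vectors inside a logarithm to express derivatives of the entropy rate. Here that pairing yields a finite certificate, without the Blackwell measure of Refs. [2, 3] or the contraction used in Refs. [6, 8, 9].

These are complexity results. We have not implemented the algorithm, and its grid was chosen for ease of proof rather than economy. The constants in Theorem 4 depend on the HMC and are not explicit. We also leave open whether Theorem 3 holds for a binary alphabet.

---

# Supplementary Materials

## Appendix A: Optimality of the Exponent

We prove Theorem 3. Fix $N\ge5$ and let $d=\lfloor(N-1)/2\rfloor$, so that $2d+1\le N\le3d$. Implied constants may depend on $N$. Given a 3-CNF formula with $M$ variables and clauses in total, we decide its satisfiability from $2^{N+d}$ entropy rates.

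### 1. From Formulas to Vector Sums

This step is a standard grouping argument; compare Ref. [22]. Give each clause a slack unknown in $\{0,1,2\}$ and the equation
$$(\text{number of true literals})+\text{slack}=3 .$$
The system is solvable exactly when the formula is satisfiable. Every left side lies between $0$ and $5$ under any assignment.

Split the $M$ unknowns into $d$ groups of size at most $q=\lceil M/d\rceil$. Split the equations into $d$ batches of size at most $q$. An *item* is a group together with an assignment to its unknowns. There are $K\le d\,3^q$ items.

Attach to each item $x$ a vector $\alpha(x)\in\mathbb Z^N$:

- Coordinates $1,\dots,d$ are the indicator of its group.
- Coordinate $d+j$, for $1\le j\le d$, is the base-6 integer whose digits are the item's contributions to the equations in batch $j$.
- Coordinate $2d+1$ makes the coordinates sum to zero. Any remaining coordinate is zero.

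Define a target $t\in\mathbb Z^N$ in the same way, with the first $d$ coordinates all equal to $1$ and with digit $3$ for every equation. All these entries are at most $U=2d\,6^q$ in absolute value.

For a word $w$ of items, let $\alpha(w)$ be the sum of their vectors. If $\alpha(w)=t$, then $w$ contains exactly one item from each group. No carries occur in that case, so the items solve the system. The converse is immediate. Thus the formula is satisfiable exactly when $\alpha(w)=t$ for some $w$, and any such $w$ has length $d$.

### 2. A Test for Equal Coordinates

For $y\in(0,\infty)^N$ and $S\subseteq\{1,\dots,N\}$, let $y_S=\sum_{i\in S}y_i$. We claim that
$$J(y):=\sum_S(-1)^{|S|+1}\phi(y_S)=\int_0^\infty\prod_{i=1}^N\big(1-e^{-sy_i}\big)\frac{ds}{s^2}.\tag{A1}$$

Call the product $P(s)$. It is bounded and is $O(s^2)$ at zero, so integration by parts turns the integral into $\int_0^\infty P'(s)\,ds/s$. Since $P'(0)=0$,
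$$P'(s)=\sum_{S\neq\emptyset}(-1)^{|S|+1}y_S\big(e^{-sy_S}-e^{-s}\big).$$
Frullani's integral $\int_0^\infty(e^{-sy}-e^{-s})\,ds/s=-\ln y$ now gives Eq. (A1).

It follows that $J$ is positive and homogeneous of degree one. Restricting the integral to $s\ge1$ gives
$$J(1,\dots,1)\ge2^{-N}.\tag{A2}$$
For an upper bound, keep only the factors for the smallest and largest coordinates and use $1-e^{-sy}\le\min(1,sy)$. This gives
$$J(y)\le y_{\min}\big(2+\ln(y_{\max}/y_{\min})\big).$$

Let $Q\ge2$ be the least power of two with
$$2K^d\,\frac{2+N\ln Q}{Q}\le2^{-N-1}.\tag{A3}$$
Then $\log Q=O(M)$. Put $y_i(w)=Q^{\alpha_i(w)-t_i}$.

If $\alpha(w)\ne t$, these exponents are integers that sum to zero and are not all zero. The smallest is $-j$ for some $j\ge1$, and the largest is at most $(N-1)j$. Hence
$$J(y(w))\le Q^{-j}(2+Nj\ln Q)\le\frac{2+N\ln Q}{Q}.\tag{A4}$$

### 3. The HMCs

Let $\theta=1/(2KQ^U)$, $Z=\sum_iQ^{-t_i}$, and $\nu_i=Q^{-t_i}/Z$. The alphabet consists of the items and the *terminal* symbols $\#,\bot_1,\dots,\bot_N$. For each $S\subseteq\{1,\dots,N\}$ and $E\subseteq\{1,\dots,d\}$, define an HMC that acts as follows in state $i$.

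- For each item $x$ whose group is in $E$, it emits $x$ and stays in $i$ with probability $\theta Q^{\alpha_i(x)}$. These probabilities total $p_i\le1/2$.
- If $i\in S$, it emits $\#$ with probability $1/2$ and $\bot_i$ with probability $1/2-p_i$.
- If $i\notin S$, it emits $\bot_i$ with probability $1-p_i$.
- After any terminal symbol, it draws the next state from $\nu$.

These HMCs satisfy the restrictions in Theorem 3. Their output consists of independent cycles, each an item word followed by a terminal symbol. The mean cycle length is the rational number $\bar\ell=\sum_i\nu_i/(1-p_i)\le2$.

Let $\mathcal H(S,E)$ be the entropy of one cycle. It is finite, since cycle lengths have geometric tails, and it satisfies
$$\mathcal H(S,E)=\bar\ell\,h_\mu .\tag{A5}$$
To see this, let $\beta(w)$ be the probability that a cycle begins with the item word $w$. In the stationary process, the items since the last terminal symbol spell $w$ with probability $\beta(w)/\bar\ell$. The next symbol depends on the past only through $w$. So $\bar\ell\,h_\mu=\sum_w\beta(w)H[\text{next symbol}\mid w]$, which is the cycle entropy by the chain rule.

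### 4. Reading Off Satisfiability

Consider
$$W=2Z\sum_{S,E}(-1)^{|S|+1}(-1)^{d-|E|}\,\mathcal H(S,E).$$
The probability of a cycle ending in $\bot_i$ depends on $S$ only through whether $i\in S$. Such cycles cancel in the sum over $S$.

A cycle $w\#$ whose items all come from groups in $E$ has probability $\theta^{|w|}y_S(w)/(2Z)$. By Eq. (A1) and homogeneity, its terms sum over $S$ to $\theta^{|w|}J(y(w))/(2Z)$. The sum over $E$ then retains exactly the words that use every group:
$$W=\sum_{w\text{ using every group}}\theta^{|w|}J(y(w)).$$

If the formula is satisfiable, Eq. (A2) and positivity give $W\ge\theta^d2^{-N}$. If it is not, Eq. (A4) applies to every term. Since $\sum_{|w|\ge d}\theta^{|w|}\le2(K\theta)^d$, Eq. (A3) gives $W\le\theta^d2^{-N-1}$.

By Eq. (A5), errors of $2^{-n}$ in the entropy rates change $W$ by at most $Z\,2^{N+d+2-n}$. As $Z\le NQ^U$, a precision $n=O(U\log Q+\log K)$ separates the two cases. Each HMC has $O(K)$ entries, each of bit length $O(U\log Q+\log K)$. Therefore
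$$B+n=O\big(M\,18^{M/d}\big).$$

Building the HMCs and forming $W$ take time $O((B+n)^{c_0})$ for an absolute constant $c_0$. An entropy algorithm running in time $O((B+n)^{\kappa N})$ would thus decide satisfiability in time
$$M^{O(1)}\,18^{(3\kappa+c_0/d)M}.$$
Choose $\kappa$ with $3\kappa\log_218<s_0/2$. For every sufficiently large fixed $N$, this time is $O(2^{s_0M})$, contradicting ETH. ∎

## Appendix B: Contraction of Predictions

We prove Theorem 4. Exterior products were used for filter stability by Atar and Zeitouni [23]. The combination of a martingale with a submultiplicative exterior-product sum is due to Benoist, Fraas, Pautrat, and Pellegrini [24], who used it for quantum trajectories under a purification hypothesis. The step added here is that, on the right subspace, no hypothesis is required.

Let $V$ be the span of all the vectors $r_w$, with the Euclidean norm. It contains $\mathbf 1$ and is invariant under each $T^{(x)}$. Let $\sigma_1(w)\ge\sigma_2(w)$ be the two largest singular values of $T^{(w)}$ restricted to $V$, with $\sigma_2=0$ if $\dim V=1$. Writing $\pi_*=\min_i\pi_i$, we have
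$$\sigma_1(w)\le\sum_{ij}T^{(w)}_{ij}\le\Pr(w)/\pi_* .\tag{B1}$$
In particular, words of probability zero have $T^{(w)}=0$ and can be ignored.

### 1. Products Approach Rank One

Let $Y_\ell=r_w/\Pr(w)$ evaluated at $w=X_{0:\ell}$. Its $i$th coordinate is $\Pr(S_0=i\mid X_{0:\ell})/\pi_i$. So $Y_\ell$ is a bounded martingale, and it converges in $L^1$. For each fixed word $w'$, it follows that
$$\sum_{|w|=\ell}\big\|T^{(w)}r_{w'}-\Pr(w'\mid w)\,r_w\big\|\le\mathbb E\,\|Y_{\ell+|w'|}-Y_\ell\|\longrightarrow0 .\tag{B2}$$

Choose a basis $r_{w_1},\dots,r_{w_p}$ of $V$. The linear map that sends each $r_{w_i}$ to $\Pr(w_i\mid w)\,r_w$ has rank at most one. The second singular value is the operator-norm distance to the maps of rank at most one. Hence, for a constant $C_0$ depending only on the basis,
$$\sigma_2(w)\le C_0\sum_{i=1}^p\big\|T^{(w)}r_{w_i}-\Pr(w_i\mid w)\,r_w\big\| .$$
By Eq. (B2), $\sum_{|w|=\ell}\sigma_2(w)\to0$.

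### 2. The Approach Is Exponential

Define
$$F(\ell)=\sum_{|w|=\ell}\sqrt{\sigma_1(w)\sigma_2(w)} .$$
The product $\sigma_1\sigma_2$ is the operator norm of the second exterior power. Therefore $F(\ell+\ell')\le F(\ell)F(\ell')$.

By Eq. (B1) and the Cauchy–Schwarz inequality, $F(\ell)\le1/\pi_*$ and
$$F(\ell)^2\le\pi_*^{-1}\sum_{|w|=\ell}\sigma_2(w)\longrightarrow0 .$$
Choose $\ell_0\ge1$ with $F(\ell_0)\le1/2$. Then
$$\sum_{|w|=\ell}\sigma_2(w)\le F(\ell)\le\pi_*^{-1}\,2^{-\lfloor\ell/\ell_0\rfloor}.\tag{B3}$$

### 3. Predictions and Entropies

The $(w,w')$ term of Eq. (6) equals
$$\frac{\big|(\eta\,r_{ww'})(\pi r_w)-(\pi\,r_{ww'})(\eta\,r_w)\big|}{\Pr(w)} .$$
The expression inside the absolute value is the pairing of $\eta\wedge\pi$ with $T^{(w)}r_{w'}\wedge T^{(w)}\mathbf 1$. Both $r_{w'}$ and $\mathbf 1$ lie in $V$, and $\|\eta\wedge\pi\|\le1$. So the numerator is at most $\sigma_1(w)\sigma_2(w)\sqrt N\,\|r_{w'}\|$.

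Now use Eq. (B1) and $\sum_{|w'|=j}\|r_{w'}\|\le N$. The left side of Eq. (6) is at most $N^{3/2}\pi_*^{-1}\sum_{|w|=\ell}\sigma_2(w)$. Equation (B3) then proves Eq. (6).

Since past and future are independent given $S_0$, we have Birch's bounds:
$$H[X_\ell\mid X_{0:\ell},S_0]\le h_\mu\le H[X_\ell\mid X_{0:\ell}] .$$
Also, $|\phi(y)-\phi(y')|\le|y-y'|^{1/2}$ on $[0,1]$, by the Cauchy–Schwarz inequality and $\int_0^1\phi'(t)^2dt=1$. The gap between Birch's bounds is therefore at most
$$\sum_i\pi_i\sum_{|w|=\ell}\Pr\nolimits_{e_i}(w)\sum_x\big|\Pr\nolimits_{e_i}(x\mid w)-\Pr\nolimits_\pi(x\mid w)\big|^{1/2}\le\big(kC\rho^\ell\big)^{1/2},$$
by Cauchy–Schwarz again and Eq. (6) with $j=1$. Enlarging $C$ and replacing $\rho$ by $\sqrt\rho$ gives Eq. (7). ∎

## Appendix C: Examples

### 1. Mixed States That Never Merge

Let
$$T^{(0)}=\frac12\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad T^{(1)}=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
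Here $T$ is positive, but both mixed-state maps are isometries. Every pair $\{(y,1-y),(1-y,y)\}$ carries an invariant measure, the phenomenon found by Kaijser [10]. So Theorem 4 cannot be strengthened from predictions to the mixed states themselves. Proposition 1 is unaffected: the potential $u(v)=\phi(v\mathbf 1)$ has constant residual $\ln2$ on $\Delta$.

### 2. Neutral Fixed Points

Let
$$T^{(0)}=\frac13\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad T^{(1)}=\frac13\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
If $y$ is the ratio of the second belief coordinate to the first, the maps are $y\mapsto y+1$ and $y\mapsto y/(1+y)$. Each has a neutral fixed point at an end of the simplex, so no iterate of the IFS contracts uniformly. Both matrices are invertible, so no word resets the mixed state. Theorem 2 nevertheless gives $n$ digits in time polynomial in $n$.

### 3. A Nonunifilar HMC That Is Not Path-Mergeable

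Let
$$T^{(0)}=\begin{pmatrix}P_1&0\\0&P_2\end{pmatrix},\qquad T^{(1)}=\begin{pmatrix}0&P_3\\P_4&0\end{pmatrix},$$
where the $P_i$ are positive $2\times2$ blocks that make $T$ stochastic. This HMC is nonunifilar, and states in different blocks remain in different blocks after any common word. It meets the hypotheses of neither Ref. [19] nor Ref. [20]. Theorem 4 gives exponential convergence for every choice of the blocks.
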